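\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ric}{{\rm Ricci}}
\newcommand{\bRic}{{\bf Ricci}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\vv}{\mathfrak v}
\newcommand{\qq}{\mathfrak q}
\newcommand{\HH}{\mathcal H}
\newcommand{\rcdkn}{{\rm RCD}(K,N)}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\title{{\bf The sharp bound for the Hausdorff dimension of $\rcdkn$ spaces}}
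\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an $\rcdkn$ space of essential dimension $n$ has Hausdorff dimension at most $\max\{n,\frac12(n-1+\sqrt{(n-1)(N-1)})\}$, and that this bound is attained. In particular, the two dimensions agree on all limits of $N$-manifolds with a lower Ricci bound if and only if $N\le 9$. We also determine the pairs $(n,N)$ for which Weyl's law always holds.
\end{abstract}

\textbf{Keywords}: curvature-dimension condition, Bochner inequality, Hausdorff dimension, Ricci limit space, Weyl's law.

\tableofcontents

\section{Introduction}

Consider a Riemannian manifold of dimension $n\ge2$ with a weighted measure $\mm=\theta\,{\rm vol}$, and suppose that its Bakry-\'Emery tensor satisfies $\Ric_N\ge K$ for some $N>n$. In polar coordinates around a point, let $e^J$ and $e^H$ be the densities of ${\rm vol}$ and of $\mm$, so that $H=J+\psi$ with $\psi=\log\theta$. Bochner's formula for the distance function gives, along each ray, the Riccati inequality
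\begin{equation}\label{riccati}
H''+\frac{(J')^2}{n-1}+\frac{(\psi')^2}{N-n}\le -K .
\end{equation}
One usually merges the two squares and keeps only
\begin{equation}\label{cd}
H''+\frac{(H')^2}{N-1}\le-K .
\end{equation}
This yields the Bishop-Gromov inequality, and with it the bound $N$ for the Hausdorff dimension of any limit of such manifolds. The number $n$ has disappeared from \eqref{cd}.

Both numbers make sense on a non-smooth $\rcdkn$ space $(X,\d,\mm)$. Such a space is $n$-rectifiable up to an $\mm$-negligible set, for a unique integer $n\le N$ called the essential dimension. For Ricci limit spaces this is due to Cheeger-Colding \cite{CC} and Colding-Naber \cite{CN}, and in general to Mondino-Naber \cite{MN} and Bru\`e-Semola \cite{BS}. Thus $\dim_\HH X\ge n$. In the other direction, $\dim_\HH X\le N$ by Sturm \cite{St} and $\dim_\HH X\le\lfloor N\rfloor$ by De Philippis-Gigli \cite{DG}, while collapsed limits of $N$-manifolds satisfy $\dim_\HH X\le N-1$ by \cite{CC}.

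Cheeger and Colding asked whether the Hausdorff dimension of a Ricci limit space is always that of its regular set. Pan-Wei \cite{PW} showed that it is not: they found limits of high-dimensional manifolds with $n=2$ and with arbitrarily large, possibly non-integer, Hausdorff dimension. Dai-Honda-Pan-Wei \cite{DHPW} then showed that spaces of this kind can violate Weyl's law, for which Ambrosio-Honda-Tewodrose \cite{AHT} had given a criterion. These examples leave three questions open.
\begin{itemize}
\item[1)] How large can $\dim_\HH X$ be, given $n$ and $N$?
\item[2)] In which dimensions $N$ does the question of Cheeger and Colding have a positive answer?
\item[3)] For which $n$ and $N$ does Weyl's law hold on every compact space?
\end{itemize}
Recently Navarro-Pan-Zhu \cite{NPZ} proved lower bounds on $N$ for a special class of ${\rm RCD}(0,N)$ spaces which arise as blow-downs in the study of fundamental groups. For general spaces we know of no upper bound for $\dim_\HH X$ which is sublinear in $N$ when $n$ is fixed.

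We answer the three questions. Put
\begin{equation}\label{lambda}
\lambda=\lambda(n,N):=\frac{\sqrt{(n-1)(N-1)}-(n-1)}2,\qquad D(n,N):=n-1+\max\{1,\lambda\}.
\end{equation}
For $n\ge2$, the sign of $\lambda-1$ is that of $N-N_*(n)$, where
\[
N_*(n):=n+4+\frac4{n-1}.
\]
The smallest value of $N_*$ is $N_*(3)=9$. Theorem \ref{th-main} states that every $\rcdkn$ space of essential dimension $n$ satisfies
\begin{equation}\label{main}
\dim_\HH X\le D(n,N)=\max\Big\{n,\ \frac{n-1+\sqrt{(n-1)(N-1)}}2\Big\},
\end{equation}
and gives the corresponding bound for covering numbers. Theorem \ref{th-weyl} states that for $N<N_*(n)$ the measure $\HH^n$ is locally finite, the singular set is $\HH^n$-negligible, and Weyl's law holds if $X$ is compact. Theorem \ref{th-ex} shows that both results are optimal for every $n\ge2$ and $N$. It follows that the question of Cheeger and Colding has a positive answer exactly for $N\le9$ (Corollary \ref{cor-nine}).

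\bigskip

Our starting point is the work of Han \cite{Han}. Building on ideas of Bakry, Savar\'e and Sturm and on Gigli's calculus \cite{G}, he showed that the Bochner inequality on $\rcdkn$ spaces improves itself: it controls separately the $n$ directions of the tangent module and the remaining $N-n$, the latter through the term $(\dv V-\tr\nabla V)^2/(N-n)$. We turn this into \eqref{riccati} along almost every ray (Theorem \ref{th-riccati}). A Hardy-type estimate then shows that the density of $\HH^n$ blows up at most like the power $-\lambda$ of the distance to the end of the ray. This bounds the number of small balls which look $n$-dimensional. The other balls are close to spaces of smaller essential dimension, and we treat them by induction on $n$.

There are two obstacles to proving \eqref{riccati}. First, $\theta$ is a priori only measurable. Its relation to $\dv V-\tr\nabla V$ was found by Honda \cite{Ho} and Brena-Gigli-Honda-Zhu \cite{BGHZ} under a uniform lower bound on $\mm(B_r)/r^n$; see also Brena-Gennaioli \cite{BG} for spaces with $\mm=\HH^n$. That lower bound is not available here, and we use instead the commutator identity of Ambrosio-Trevisan \cite{AT}, applied to heat kernels in the spirit of \cite{BS}. Second, the gradient of a distance function is not a Sobolev vector field. We regularize it by the heat flow, following the Eulerian method of Otto-Westdickenberg \cite{OW} and Daneri-Savar\'e \cite{DS}, which was adapted to metric measure spaces in \cite{AGS,EKS}.

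\section{Preliminaries}

Let $M=(X,\d,\mm)$ be an $\rcdkn$ space with $1<N<\infty$ and ${\rm supp}\,\mm=X$. There is no loss in assuming $K\le0$, and we do so throughout. The space $X$ is proper, and $\mm$ is uniformly locally doubling by the Bishop-Gromov inequality. Normalized pointed $\rcdkn$ spaces form a compact class for pointed measured Gromov-Hausdorff (pmGH) convergence \cite{EKS,GMS}. We write $\Cov(S,r)$ for the least number of balls of radius $r$ which cover $S$, and $\omega_n$ for the volume of the unit ball of $\R^n$.

\begin{proposition}[\cite{MN,BS,AHT,GP,Ki,KL}]\label{structure}
There is a unique integer $n\in[0,N]$ for which the set $\mathcal R$ of points $x$ having $\R^n$ as unique tangent space and satisfying
\[
\theta(x):=\lim_{r\to0}\frac{\mm(B_r(x))}{\omega_nr^n}\in(0,\infty)
\]
has full measure. The set $\mathcal R$ is countably $\HH^n$-rectifiable, $\mm=\theta\,\HH^n|_{\mathcal R}$, and the tangent module has dimension $n$. The essential dimension $n$ is lower semicontinuous under pmGH convergence. If $n\le1$, then $X$ is a point, an interval, a half-line, a line or a circle.
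\end{proposition}

We put $\psi:=\log\theta$ and $\vv:=\HH^n|_{\mathcal R}=\theta^{-1}\mm$. Let $P_t$ be the heat flow, $p_t^x=p_t(x,\cdot)$ its kernel, and $k_t(x):=p_t(x,x)$.

\begin{proposition}[\cite{JLZ,Da,AHT}]\label{heat}
There is $C=C(K,N)$ such that for $t\in(0,1]$, $x\in X$ and $\mm$-a.e.\ $y$,
\[
\big(p_t^x+\sqrt t\,|\nabla p_t^x|+t|\Delta p_t^x|\big)(y)\le G_t(x,y):=\frac{C}{\mm(B_{\sqrt t}(x))}\,e^{-\d^2(x,y)/(Ct)},
\]
and $k_t(x)\,\mm(B_{\sqrt t}(x))\ge1/C$. For $x\in\mathcal R$ we have $(4\pi t)^{n/2}k_t(x)\to1/\theta(x)$ as $t\to0$.
\end{proposition}

By the Bishop-Gromov inequality, $x$ and $y$ may be exchanged in $G_t$ after enlarging $C$, and the integral of $(1+\d(x,y)/\sqrt t)\,G_t(x,y)$ in either variable is bounded in terms of $K$ and $N$.

We use the calculus of \cite[Chapter 3]{G}. Test functions are the bounded Lipschitz functions $f\in {\rm D}(\Delta)$ with $\Delta f\in W^{1,2}$. They include $P_tf$ for $f\in L^2\cap L^\infty$ and $t>0$. Test vector fields are finite sums of fields $g\nabla f$ with $f,g$ test functions. They are dense in $H^{1,2}_H(TM)$, the form domain of the Hodge Laplacian $\Delta_{\rm H}\ge0$. This space is stable under multiplication by test functions, and $\nabla$ and $\dv$ map it continuously into $L^2$. The semigroup $\vec P_t=e^{-t\Delta_{\rm H}}$ satisfies $\vec P_t\nabla f=\nabla P_tf$ for $f\in W^{1,2}$. The measure-valued Ricci tensor is a symmetric bilinear map on $H^{1,2}_H(TM)$ such that
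\begin{equation}\label{weitz}
\begin{gathered}
\int\la\Delta_{\rm H}U,V\ra\,\d\mm=\int\la\nabla U,\nabla V\ra_{\rm HS}\,\d\mm+\bRic(U,V)(X),\\
\bRic(fV,V)=f\,\bRic(V,V)
\end{gathered}
\end{equation}
for $U\in{\rm D}(\Delta_{\rm H})$, $V\in H^{1,2}_H(TM)$ and test functions $f$. We write
\[
Z(V):=\dv V-\tr\nabla V .
\]

\begin{proposition}[Han, {\cite[Theorem 4.3]{Han}}]\label{han}
If $n<N$, then every $V\in H^{1,2}_H(TM)$ satisfies
\[
\bRic(V,V)\ge\Big(K|V|^2+\frac{Z(V)^2}{N-n}\Big)\mm .
\]
\end{proposition}

The next two results describe curves of measures and polar coordinates.

\begin{proposition}[\cite{GH}]\label{ce}
Let $\mu_s=\rho_s\mm$ be a $W_2$-continuous curve with uniformly bounded densities. If $\partial_s\rho_s+\dv w_s=0$ in duality with $W^{1,2}$ and $\iint|w_s|^2/\rho_s\,\d\mm\,\d s<\infty$, then the curve is absolutely continuous and $|\dot\mu_s|^2\le\int|w_s|^2/\rho_s\,\d\mm$ for a.e.\ $s$. If the curve is Lipschitz, there are such vector fields $w_s$ for which equality holds.
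\end{proposition}

\begin{proposition}[\cite{CM1,CM2,CMi,GRS}]\label{polar}
Assume that $X$ is not a point, and fix $x\in X$. Then $\mm$-a.e.\ point is joined to $x$ by a unique geodesic. There are a probability space $(Q,\qq)$ and a measurable family of disjoint unit speed geodesics $\gamma_\alpha:(0,L_\alpha)\to X$, $\alpha\in Q$, with $\d(x,\gamma_\alpha(t))=t$ and
\[
\mm=\int_Q(\gamma_\alpha)_\#\big(h_\alpha(t)\,\d t\big)\,\d\qq(\alpha).
\]
Here $h_\alpha>0$, and $H_\alpha:=\log h_\alpha$ is locally semiconcave and satisfies \eqref{cd}.
\end{proposition}

Given $R>0$, set $L:=\min\{L_\alpha,R+1\}$. Riccati comparison in \eqref{cd} gives
\begin{equation}\label{logder}
-\frac{C}{L-t}\le H_\alpha'(t)\le\frac Ct\qquad\text{on }(0,L),\qquad C=C(K,N,R).
\end{equation}

Finally, we recall the existence of almost linear harmonic functions.

\begin{proposition}[\cite{BPS}]\label{splitting}
For every $\delta>0$ there is $\eps=\eps(\delta,N)>0$ with the following property. If a normalized pointed ${\rm RCD}(-\eps,N)$ space $(X,\d,\mm,y)$ is $\eps$-close to $\R^n$ in the pmGH sense, then there is a $C(N)$-Lipschitz harmonic map $u:B_2(y)\to\R^n$ such that, for all $a,b$,
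\[
\int_{B_2(y)}\Big(|{\rm Hess}\,u_a|^2_{\rm HS}+\big|\la\nabla u_a,\nabla u_b\ra-\delta_{ab}\big|\Big)\d\mm\le\delta\,\mm(B_2(y)).
\]
\end{proposition}

\section{Improved Riccati inequality}

Throughout this section $2\le n<N$. We begin by showing that $Z(V)$ acts as the derivative of $\psi$ along $V$.

\begin{lemma}\label{lemma-psi}
Let $F\in C^1(\R)$ be bounded with bounded derivative, let $g$ be a test function and let $V\in H^{1,2}_H(TM)$. Then
\[
\int F(\psi)\dv(gV)\,\d\mm=-\int g\,F'(\psi)\,Z(V)\,\d\mm .
\]
\end{lemma}

\begin{proof}
Let $t\in(0,1]$. By Proposition \ref{heat}, $k_t(y)=\int p_{t/2}(x,y)^2\,\d\mm(x)$ satisfies $|\nabla\log k_t|\le C/\sqrt t$. We claim that
\begin{equation}\label{claim}
\la V,\nabla\log k_t\ra\to-Z(V)\qquad\text{in }L^2(\mm)\text{ as }t\to0 .
\end{equation}
This implies the lemma. Indeed, $\psi_t:=-\log((4\pi t)^{n/2}k_t)$ tends to $\psi$ a.e., and $F(\psi_t)$ is bounded and Lipschitz. Since $gV$ and $\dv(gV)$ are integrable,
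\[
\int F(\psi_t)\dv(gV)\,\d\mm=\int gF'(\psi_t)\la V,\nabla\log k_t\ra\,\d\mm ,
\]
and we can let $t\to0$.

To prove \eqref{claim}, first let $V$ be a test vector field. For $s\in[t/2,t)$ and $x\in X$, put
\[
u:=p_s^x,\qquad \bar u:=p_{t-s}^x,\qquad I_s(x):=\int\bar u\,\la V,\nabla u\ra\,\d\mm .
\]
Both $u$ and $\bar u$ are test functions. Integrating by parts we find
\begin{align*}
I_{t/2}&=-\frac12\int(p^x_{t/2})^2\dv V\,\d\mm,\\
\partial_sI_s&=-\int\big(\la V,\nabla u\ra\Delta\bar u+\la V,\nabla\bar u\ra\Delta u+\bar u\,\Delta u\dv V\big)\d\mm\\
&=\int\Big(2(\nabla V)^{\rm sym}(\nabla u,\nabla\bar u)-\big(\la\nabla u,\nabla\bar u\ra+\bar u\Delta u\big)\dv V\Big)\d\mm .
\end{align*}

Next we identify the limit of $I_s$ as $s\uparrow t$. Let $\Phi_s(y)\in L^2(\mm)$ be the function $x\mapsto\la V,\nabla p_s^x\ra(y)$. Its norm is locally bounded in $y$, and $(\Phi_s,e)_{L^2}=\la V,\nabla P_se\ra$ a.e.\ for each $e\in L^2(\mm)$. Hence $\Phi_s(y)=P_{s-t/2}\Phi_{t/2}(y)$ for a.e.\ $y$, and
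\[
(p_{t-s}^y,\Phi_s(y))_{L^2}=(p_{t/2}^y,\Phi_{t/2}(y))_{L^2}=\tfrac12\la V,\nabla k_t\ra(y).
\]
The last equality follows by writing $k_t=\sum_i(P_{t/2}e_i)^2$ for an orthonormal basis $(e_i)$ of $L^2(\mm)$. Now let $\varphi$ be Lipschitz with bounded support. In the double integral $\int\varphi(x)I_s(x)\,\d\mm(x)$, replacing $\varphi(x)$ by the value of $\varphi$ at the inner variable causes an error $O(\sqrt{t-s})$. Therefore $\int\varphi I_s\,\d\mm\to\frac12\int\varphi\la V,\nabla k_t\ra\,\d\mm$.

Integrating $\partial_sI_s$ from $t/2$ to $t$, we obtain
\begin{equation}\label{repr}
\la V,\nabla\log k_t\ra=\mathcal A_t(\nabla V)-\mathcal B_t(\dv V),
\end{equation}
where, for a $2$-tensor $S$ and a function $f$,
\begin{align*}
\mathcal A_tS(x)&:=\frac4{k_t(x)}\int_{t/2}^t\int S^{\rm sym}(\nabla u,\nabla\bar u)\,\d\mm\,\d s,\\
\mathcal B_tf(x)&:=\frac1{k_t(x)}\int f(p^x_{t/2})^2\,\d\mm+\frac2{k_t(x)}\int_{t/2}^t\int f\big(\la\nabla u,\nabla\bar u\ra+\bar u\Delta u\big)\d\mm\,\d s .
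\end{align*}
These integrals converge: by Proposition \ref{heat}, both kernels are bounded by
\[
CG_{t/2}(x,y)+C\int_0^{t/2}G_s(x,y)\frac{\d s}{\sqrt{ts}} .
\]
By Schur's test, $\mathcal A_t$ and $\mathcal B_t$ are bounded on $L^2$ uniformly in $t$, and their commutators with multiplication by a bounded Lipschitz function have norm $O(\sqrt t)$. In particular \eqref{repr} extends to all $V\in H^{1,2}_H(TM)$. Since $\mathcal B_t1=1$, the same kernel bound gives $\mathcal B_tf\to f$ in $L^2$ for Lipschitz $f$ with bounded support, and hence for all $f\in L^2$.

It remains to show that $\mathcal A_tS\to\tr S$ in $L^2$. Let $f$ be a test function and $U$ a test vector field. Comparing \eqref{repr} for $fU$ with $f$ times \eqref{repr} for $U$, we get
\[
\mathcal A_t(\nabla f\otimes U)-\mathcal B_t\la\nabla f,U\ra=[f,\mathcal A_t]\nabla U-[f,\mathcal B_t]\dv U\longrightarrow0 .
\]
So $\mathcal A_t(\nabla f\otimes U)\to\tr(\nabla f\otimes U)$. These tensors span a dense subspace of the $L^2$ tensors, and \eqref{claim} follows.
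\end{proof}

We now transfer Proposition \ref{han} to Wasserstein geodesics. The squares are written in dual form, with multipliers $a$ and $b$, so that the inequality can later be localized on single rays.

\begin{proposition}\label{prop-geo}
Let $\mu_s=\rho_s\mm$, $s\in I=[s_0,s_1]$, be a $W_2$-geodesic of constant speed $W$, whose densities are uniformly bounded and vanish outside a fixed ball. Let $F$ be as in Lemma \ref{lemma-psi}, let $a,b\in C^\infty(I)$, and put
\begin{gather*}
E(s):=\int\rho_s\log\rho_s\,\d\mm,\qquad\Theta(s):=\int F(\psi)\,\d\mu_s,\\
\Xi(s):=na(s)^2+(N-n)\int\big(a(s)+b(s)F'(\psi)\big)^2\d\mu_s .
\end{gather*}
Then, in the sense of distributions on $(s_0,s_1)$,
\begin{equation}\label{geo}
E''\ge KW^2-2aE'+2b\,\Theta'-\Xi .
\end{equation}
\end{proposition}

\begin{proof}
Take $w_s$ from Proposition \ref{ce} with $\int|w_s|^2/\rho_s\,\d\mm=W^2$. These fields are bounded in $L^1\cap L^2$. For $\sigma\in(0,1]$ put
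\[
\rho:=P_\sigma\rho_s>0,\qquad w:=\vec P_\sigma w_s .
\]
Since $\int\la w,\nabla f\ra\,\d\mm=\int\la w_s,\nabla P_\sigma f\ra\,\d\mm$, we have $\partial_s\rho=-\dv w$. Define $E,\Theta,\Xi$ on $I\times[0,1]$ by using $\rho$ in place of $\rho_s$. They are bounded, and continuous in $\sigma$.

Fix a small $\delta>0$. By Proposition \ref{heat} and the standard regularizing properties of the heat flow \cite{AGS}, the following quantities are bounded on $I\times[\delta,1]$: the norms of $\dv w$ in $L^1\cap L^2$ and of $\Delta\rho$ in $L^1\cap L^\infty$, and the Fisher information $\int|\nabla\rho|^2/\rho\,\d\mm$. In particular $(s,\sigma)\mapsto\rho$ is Lipschitz there, with values in $L^1\cap L^2$.

For $\kappa\in(0,1)$ put
\begin{gather*}
\hat\rho:=\rho+\kappa,\qquad V:=w/\hat\rho,\\
A_\kappa:=\int\frac{|w|^2}{\hat\rho}\,\d\mm,\qquad E_\kappa:=\int(\hat\rho\log\hat\rho-\kappa\log\kappa)\,\d\mm .
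\end{gather*}
Both $\rho$ and $1/\hat\rho-1/\kappa$ are test functions, so $V\in H^{1,2}_H(TM)$. The functions $E_\kappa$ and $\Theta$ are Lipschitz on $I\times[\delta,1]$, and $E_\kappa$ decreases to $E$ as $\kappa\downarrow0$.

\emph{The heat flow decreases the action.} We use \eqref{weitz} with $U=w=\hat\rho V$, together with the identity $2\int\la\nabla\rho\otimes V,\nabla V\ra_{\rm HS}\,\d\mm=-\int|V|^2\Delta\rho\,\d\mm$. This gives
\begin{align*}
-\tfrac12\partial_\sigma A_\kappa&=\int\la\Delta_{\rm H}w,V\ra\,\d\mm+\frac12\int|V|^2\Delta\rho\,\d\mm\\
&=\int\hat\rho\,|\nabla V|_{\rm HS}^2\,\d\mm+\int\hat\rho\,\d\bRic(V,V).
\end{align*}
The tangent module has dimension $n$, so Proposition \ref{han} implies
\begin{equation}\label{dissip}
-\tfrac12\partial_\sigma A_\kappa\ge KA_\kappa+\int\Big(\frac{(\tr\nabla V)^2}n+\frac{Z(V)^2}{N-n}\Big)\rho\,\d\mm .
\end{equation}
In particular $A_\kappa\le e^{-2K\sigma}W^2$, and the same bound holds for $\int|w|^2/\rho\,\d\mm$. By Young's inequality, the bracket in \eqref{dissip} is at least
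\[
2a\dv V+2bF'(\psi)Z(V)-na^2-(N-n)\big(a+bF'(\psi)\big)^2 .
\]
We have $\int\rho\dv V\,\d\mm=-\int\la\nabla\rho,w\ra/\hat\rho\,\d\mm=-\partial_sE_\kappa$. Since $\rho V=w-\kappa V$, Lemma \ref{lemma-psi} gives
\[
\int\rho F'(\psi)Z(V)\,\d\mm=\partial_s\Theta+\int F(\psi)\Big(\frac\kappa{\hat\rho}\dv w-\frac\kappa{\hat\rho^2}\la w,\nabla\rho\ra\Big)\d\mm .
\]
The last integrand tends to zero with $\kappa$, and it is dominated by a multiple of $|\dv w|+|w||\nabla\rho|/\rho$, whose integral is bounded. Recalling that $K\le0$, we conclude that
\begin{equation}\label{lower}
-\tfrac12\partial_\sigma A_\kappa\ge Ke^{-2K\sigma}W^2-2a\,\partial_sE_\kappa+2b\,\partial_s\Theta-\Xi+o(1),
\end{equation}
where $o(1)\to0$ in $L^1(I\times[\delta,1])$ as $\kappa\to0$.

\emph{The geodesic minimizes the action.} Let $\tau\in C_c^\infty(s_0,s_1)$ be nonnegative, and let $\varsigma(s):=\delta+\eps\tau(s)$ with $\eps>0$ small. The curve $s\mapsto P_{\varsigma(s)}\mu_s$ solves the continuity equation with the field $j:=w-\varsigma'\nabla\rho$, evaluated at $\sigma=\varsigma(s)$. From $|w|^2\ge|j|^2+2\varsigma'\la j,\nabla\rho\ra$ we get
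\[
A_\kappa(s,\varsigma(s))\ge\int\frac{|j|^2}{\hat\rho}\,\d\mm+2\varsigma'(s)\frac{\d}{\d s}E_\kappa(s,\varsigma(s)).
\]
We integrate in $s$, integrate the last term by parts and let $\kappa\to0$. By monotone convergence and Proposition \ref{ce},
\begin{equation}\label{upper}
\limsup_{\kappa\to0}\frac12\int_I\big(A_\kappa(s,\delta)-A_\kappa(s,\varsigma(s))\big)\d s\le e_\delta+\eps\int_I\tau''E(s,\varsigma(s))\,\d s,
\end{equation}
where
\[
2e_\delta:=e^{-2K\delta}W^2|I|-|I|^{-1}W_2^2(P_\delta\mu_{s_0},P_\delta\mu_{s_1}).
\]
Since $(\mu_s)$ is a geodesic, $e_\delta\to0$ as $\delta\to0$.

\emph{Conclusion.} Integrate \eqref{lower} over $\Omega:=\{(s,\sigma):\delta<\sigma<\varsigma(s)\}$. For Lipschitz $\Phi$ and smooth $c=c(s)$ we have
\[
\iint_\Omega c\,\partial_s\Phi=-\iint_\Omega c'\Phi-\eps\int_Ic\,\tau'\,\Phi(s,\varsigma(s))\,\d s .
\]
Using this for $E_\kappa$ and $\Theta$, letting $\kappa\to0$ and comparing with \eqref{upper}, we obtain
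\begin{align*}
e_\delta+\eps\int_I\tau''E(s,\varsigma(s))\,\d s\ge{}&\iint_\Omega\big(Ke^{-2K\sigma}W^2+2a'E-2b'\Theta-\Xi\big)\\
&+2\eps\int_I\tau'\,(aE-b\Theta)(s,\varsigma(s))\,\d s .
\end{align*}
Let $\delta\to0$, divide by $\eps$ and let $\eps\to0$. The result is \eqref{geo} tested against $\tau$.
\end{proof}

To pass from $n$ to $n-1$, we stretch the transported measure in the radial direction, as is done for the curvature-dimension condition in \cite{CM1}.

\begin{theorem}\label{th-riccati}
Fix $x\in X$ and use the notation of Proposition \ref{polar}. For $\qq$-a.e.\ $\alpha$, the function $\psi_\alpha:=\psi\circ\gamma_\alpha$ belongs to $W^{1,2}_{\rm loc}(0,L_\alpha)$, and with $J_\alpha:=H_\alpha-\psi_\alpha$ we have
\[
H_\alpha''+\frac{(J_\alpha')^2}{n-1}+\frac{(\psi_\alpha')^2}{N-n}\le-K
\]
in the sense of distributions.
\end{theorem}

\begin{proof}
Let $I\subset(0,\infty)$ be a compact interval and let $\ell$ be a positive affine function on $I$. Let $I'\subset(0,\infty)$ be a compact interval containing $I$ in its interior. Let $Q'\subset Q$ be a set of positive measure on which $L_\alpha>\max I'$ and $\sup_{I'}|H_\alpha|$ is bounded. For small $\eps>0$ and $s\in I$, let $\mu_s$ be the law of
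\[
\gamma_\alpha\big(s+\eps u\ell(s)\big),
\]
where $\alpha$ has law $\qq|_{Q'}/\qq(Q')$ and $u$ is independent and uniform in $[0,1]$.

This curve of measures is $W$-Lipschitz, with $W^2=\int_0^1(1+\eps u\ell')^2\,\d u$. Its image under the $1$-Lipschitz map $\d(x,\cdot)$ is a geodesic of speed $W$ in the Wasserstein space of $\R$. So $(\mu_s)$ is itself a geodesic of speed $W$. Its density takes the values $0$ and $1/(\qq(Q')\,\eps\,\ell(s)h_\alpha)$. Hence Proposition \ref{prop-geo} applies, and up to an additive constant
\[
E(s)=-\log\ell(s)-\frac1{\qq(Q')}\int_{Q'}\int_0^1H_\alpha(s+\eps u\ell(s))\,\d u\,\d\qq(\alpha).
\]
The functions $\Theta$ and $\Xi$ are averages of the same form, with bounded integrands. Let $\eps\to0$ in \eqref{geo} and put $c:=\ell'/\ell$, so that $(-\log\ell)''=c^2$. We obtain the average over $Q'$ of the distributional inequality
\begin{equation}\label{ray}
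\begin{split}
c^2-H_\alpha''\ge{}& K+2a(c+H_\alpha')+2b\,(F(\psi_\alpha))'\\
&-na^2-(N-n)\big(a+bF'(\psi_\alpha)\big)^2 .
\end{split}
\end{equation}
As $Q'$ is arbitrary, \eqref{ray} holds against any given nonnegative $\tau\in C^\infty_c$ for a.e.\ $\alpha$ with $L_\alpha>\max I$.

Choose bounded smooth functions $F_i$ with $0\le F_i'\le1$ and $F_i(t)=t$ for $|t|\le i$. By separability, for a.e.\ $\alpha$ the inequality \eqref{ray} holds for all $F=F_i$, all $I\subset(0,L_\alpha)$ and $\ell$ with rational data, and all smooth $a,b$. Fix such an $\alpha$, for which moreover $\psi_\alpha$ is finite a.e.

Take $a=0$ and $\ell=1$, and test \eqref{ray} against a function equal to $1$ on a given interval $I''\Subset(0,L_\alpha)$. For all $b\in C_c^\infty(I'')$ we get
\[
-2\int b'F_i(\psi_\alpha)\,\d t\le C+(N-n)\int b^2\,\d t,
\]
with $C$ independent of $i$ and $b$. So the derivatives of $F_i(\psi_\alpha)$ are bounded in $L^2(I'')$. Since $F_i(\psi_\alpha)\to\psi_\alpha$ a.e., it follows that $\psi_\alpha\in W^{1,2}_{\rm loc}$.

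In particular $\psi_\alpha$ is locally bounded, and we may take $F(t)=t$ in \eqref{ray}. The singular part of the measure $H_\alpha''$ is nonpositive by semiconcavity. Its absolutely continuous part satisfies, at a.e.\ point,
\[
-H_\alpha''\ge K-c^2+2a(c+J_\alpha')-na^2+2(a+b)\psi_\alpha'-(N-n)(a+b)^2
\]
for a dense set of triples $(a,b,c)\in\R^3$, and hence for all of them. We conclude by choosing $a=c=J_\alpha'/(n-1)$ and $a+b=\psi_\alpha'/(N-n)$.
\end{proof}

The function $e^{J_\alpha}=h_\alpha/(\theta\circ\gamma_\alpha)$ is the density of $\vv$ along the ray. We now bound its growth near the end of the ray. With $\lambda$ as in \eqref{lambda}, the number $\beta:=\lambda/(n-1)$ satisfies
\begin{equation}\label{beta}
4(n-1)\beta(\beta+1)=N-n .
\end{equation}

\begin{corollary}\label{cor-jac}
Let $0<t_0\le R$ and $L:=\min\{L_\alpha,R+1\}$. There is $C=C(K,N,t_0,R)$ such that, for $\qq$-a.e.\ $\alpha$ and a.e.\ $t\in[t_0,L)$,
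\[
\frac{h_\alpha(t)}{\theta(\gamma_\alpha(t))}\le\frac{C}{(L-t)^{\lambda}}\,\frac{h_\alpha(t/2)}{\theta(\gamma_\alpha(t/2))}.
\]
\end{corollary}

\begin{proof}
We drop the index $\alpha$. Multiply the inequality of Theorem \ref{th-riccati} by $L-s$, integrate over $s\in(t/2,t)$, and integrate the term with $H''$ by parts. By \eqref{logder},
\begin{multline*}
\int_{t/2}^t\Big((L-s)\frac{(J')^2}{n-1}+J'+(L-s)\frac{(\psi')^2}{N-n}+\psi'\Big)\d s\\
\le (L-t/2)H'(t/2)-(L-t)H'(t)+|K|L^2\le C .
\end{multline*}
On the left we use
\[
(L-s)\frac{(J')^2}{n-1}\ge2\beta J'-\frac{(n-1)\beta^2}{L-s},\qquad(L-s)\frac{(\psi')^2}{N-n}+\psi'\ge-\frac{N-n}{4(L-s)} .
\]
By \eqref{beta}, $(n-1)\beta^2+(N-n)/4=(1+2\beta)\lambda$. Therefore
\[
J(t)-J(t/2)\le\lambda\log\frac{L-t/2}{L-t}+C .\qedhere
\]
\end{proof}

\section{Hausdorff dimension}

A bound on $\vv$ only controls the number of balls which carry a definite amount of this measure. We give such balls a name.

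\begin{definition}
Let $\eta\in(0,1)$. A ball $B$ of radius $r$, in a space of essential dimension $n$, is \emph{$\eta$-thick} if the set
\[
B^\eta:=\big\{y\in B\cap\mathcal R:\ \theta(y)\le\eta^{-1}r^{-n}\mm(B)\big\}
\]
satisfies $\mm(B^\eta)\ge\eta\,\mm(B)$. Otherwise $B$ is \emph{$\eta$-thin}.
\end{definition}

This notion is invariant under rescaling of $\d$ and of $\mm$. For $r\in(0,1]$ put
\[
\Psi(r):=r^{-n}\Big(1+\int_r^1t^{-\lambda}\,\d t\Big).
\]
Thus $\Psi(r)$ is comparable to $r^{-D(n,N)}$ if $\lambda\ne1$, and equals $r^{-n}(1+|\log r|)$ if $\lambda=1$.

\begin{proposition}\label{prop-thick}
Let $2\le n<N$, let $B\subset X$ be a ball and let $\eta\in(0,1)$. There is a constant $C$ such that, for every $r\in(0,1]$, any family of disjoint $\eta$-thick balls of radius $r$ contained in $B$ has at most $C\Psi(r)$ members.
\end{proposition}

\begin{proof}
Constants in this proof depend only on $M$, $B$ and $\eta$. Let $B_1,\dots,B_m$ be the balls, let $R:={\rm diam}\,B$, and put
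\[
\pi:=\frac1m\sum_{i=1}^m\frac{\mm|_{B_i}}{\mm(B_i)},\qquad S:=\bigcup_{i=1}^mB_i^\eta .
\]
By the definition of thickness,
\begin{equation}\label{pi}
\pi(S)\ge\eta,\qquad\pi|_S\le\frac{\vv}{m\,\eta\,r^n}.
\end{equation}

We first choose the centre of the polar coordinates. Given $t_0\in(0,R)$ and $\xi>0$, call a pair $(x,y)$ \emph{good} if $\d(x,y)\ge t_0$, the two points have a unique midpoint, and this midpoint lies in $\{\theta\ge\xi\}$. Apply Proposition \ref{polar} with centre $y\in B$. By \eqref{logder} we have $h_\alpha(t)\le Ch_\alpha(t/2)$ for $t\le R$. So the map sending $x$ to the midpoint of $x$ and $y$ pushes $\mm|_B$ to a measure which is at most $C\mm$ and is supported in a fixed ball. Since $\theta>0$ a.e.\ and $\mm$ has no atoms, we can fix $t_0$ and $\xi$ such that
\[
\mm\big(\{x\in B:(x,y)\text{ is not good}\}\big)\le\tfrac\eta3\,\mm(B)\qquad\text{for every }y\in B .
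\]
By Fubini's theorem there is $x\in B$ for which $Y:=\{y\in B:(x,y)\text{ is good}\}$ satisfies $\pi(Y)\ge1-\eta/3$. From now on we use polar coordinates centred at this $x$. We may assume $r\le t_0/4$, since otherwise the claim follows from doubling.

Next we remove the ends of the rays. For $\delta\in(0,1)$ let
\[
T:=\{\gamma_\alpha(t):\ t\ge t_0,\ L_\alpha-\delta r<t<L_\alpha\}.
\]
Suppose that $\gamma_\alpha$ meets $T\cap B_i$. Then $\gamma_\alpha([L_\alpha-2r,L_\alpha-r])$ lies in the concentric ball $3B_i$, and the upper bound in \eqref{logder} gives
\[
\int_{L_\alpha-\delta r}^{L_\alpha}h_\alpha\,\d t\le C\delta\int_{L_\alpha-2r}^{L_\alpha-r}h_\alpha\,\d t .
\]
Hence $\mm(T\cap B_i)\le C\delta\,\mm(3B_i)\le C'\delta\,\mm(B_i)$. Fix $\delta$ with $C'\delta\le\eta/3$. Then $\pi((S\cap Y)\setminus T)\ge\eta/3$, and \eqref{pi} yields
\begin{equation}\label{count}
m\le3\eta^{-2}r^{-n}\,\vv(Y\setminus T).
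\end{equation}

Finally, let $L=\min\{L_\alpha,R+1\}$. If $\gamma_\alpha(t)\in Y\setminus T$, then $t\ge t_0$, $L-t\ge\delta r$ and $\theta(\gamma_\alpha(t/2))\ge\xi$. Moreover $h_\alpha(t/2)\le C\int_{t_0/4}^{t_0/2}h_\alpha$ by \eqref{logder}. Integrating the estimate of Corollary \ref{cor-jac} in $t$ and $\alpha$, we get
\[
\vv(Y\setminus T)\le C\,\mm(B_{t_0}(x))\int_{\delta r}^{R+1}s^{-\lambda}\,\d s\le Cr^n\Psi(r).
\]
Together with \eqref{count}, this proves the proposition.
\end{proof}

Thin balls can be covered as efficiently as spaces of smaller essential dimension.

\begin{lemma}\label{lemma-thin}
Let $2\le n\le N$ and $D'>0$. Assume that in every $\rcdkn$ space of essential dimension at most $n-1$, bounded sets have upper box dimension less than $D'$. Then there are $\eta\in(0,1)$ and $i_0\in\N$ with the following property. In any $\rcdkn$ space of essential dimension $n$, each $\eta$-thin ball of radius $r\le1$ is covered by at most $2^{iD'}$ balls of radius $2^{-i}r$, for some $i\in\{1,\dots,i_0\}$.
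\end{lemma}

\begin{proof}
Suppose that the statement fails for $\eta=1/j$ and $i_0=j$, for every $j\ge2$. After rescaling, the offending balls are unit balls $B_1(z_j)$ of measure $1$ in $\rcdkn$ spaces $(X_j,\d_j,\mm_j)$. We may assume that these converge to a pointed space $(X_\infty,z)$. Its essential dimension is at most $n$.

If it is at most $n-1$, then $\Cov(B_2(z),2^{-i-1})\le2^{iD'}$ for some $i\ge1$. Hence $\Cov(B_1(z_j),2^{-i})\le2^{iD'}$ for large $j$, a contradiction.

So $X_\infty$ has essential dimension $n$, and some $y\in B_{1/2}(z)$ has tangent space $\R^n$. Let $y_j\to y$. By Proposition \ref{splitting}, there are $s\in(0,1/8)$ and, for large $j$, harmonic maps $u:B_{2s}(y_j)\to\R^n$ with uniformly bounded Lipschitz constants and $L^2$ norms of the Hessians, such that the matrix $\Gamma=(\la\nabla u_a,\nabla u_b\ra)$ satisfies
\[
\int\zeta\det\Gamma\,\d\mm_j\ge c>0 .
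\]
Here $\zeta:X_j\to[0,1]$ is a $(2/s)$-Lipschitz function equal to $1$ on $B_s(y_j)$ and to $0$ outside $B_{3s/2}(y_j)$, and $c$ and $C$ denote constants independent of $j$.

We use the integration by parts familiar from Malliavin calculus. The vector fields $V_a:=\zeta\sum_b({\rm cof}\,\Gamma)_{ab}\nabla u_b$ satisfy
\[
\la V_a,\nabla u_b\ra=\delta_{ab}\,\zeta\det\Gamma,\qquad \|\dv V_a\|_{L^1}\le C .
\]
So the measure $\nu:=u_\#(\zeta\det\Gamma\,\mm_j)$ satisfies $|\int\partial_a\varphi\,\d\nu|\le C\|\varphi\|_\infty$ for $\varphi\in C_c^1(\R^n)$. By the Sobolev inequality for functions of bounded variation, $\nu$ has a density of norm at most $C$ in $L^{n/(n-1)}$.

The set $S:=\{\theta>j\}\cap\mathcal R\cap B_{2s}(y_j)$ has $\HH^n(S)\le1/j$. By H\"older's inequality,
\[
\int_S\zeta\det\Gamma\,\d\mm_j\le\nu(u(S))\le C\,\HH^n(u(S))^{1/n}\le Cj^{-1/n}.
\]
Since $\zeta\det\Gamma$ is bounded, $\mm_j(B_1(z_j)\cap\{\theta\le j\})$ stays away from zero. Thus $B_1(z_j)$ is $(1/j)$-thick for large $j$, again a contradiction.
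\end{proof}

We can now prove the main result.

\begin{theorem}\label{th-main}
Let $(X,\d,\mm)$ be an $\rcdkn$ space of essential dimension $n\ge1$. For every ball $B\subset X$ there is a constant $C$ such that
\begin{equation}\label{cover}
\Cov(B,r)\le C\,\Psi(r)\qquad\text{for all }r\in(0,1].
\end{equation}
In particular
\[
n\le\dim_\HH X\le D(n,N).
\]
Moreover, for each $D''>D(n,N)$ there is $C=C(K,N,D'')$ such that $\Cov(B_R(x),r)\le C(R/r)^{D''}$ for all $x\in X$ and $0<r\le R\le1$.
\end{theorem}

\begin{proof}
We prove \eqref{cover} by induction on $n$, for all $N$ at once. For $n=1$ it follows from Proposition \ref{structure}. Let $n\ge2$. We may assume $n<N$, because $\Psi(r)$ is comparable to $r^{-n}$ both for $N=n$ and for $N=n+1$. Choose $D'$ with
\[
D(n-1,N)<D'<D(n,N).
\]
By the inductive hypothesis, Lemma \ref{lemma-thin} applies and provides $\eta$ and $i_0$.

We construct finite covers $\mathcal F_j$ of $B$ by balls with dyadic radii in $[2^{-j-i_0},2^{-j}]$. Balls which miss $B$ are always discarded, so all balls lie in a fixed larger ball $B^+$. Let $\mathcal F_0$ be a cover by unit balls. To obtain $\mathcal F_{j+1}$ from $\mathcal F_j$, proceed as follows.
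\begin{itemize}
\item[(a)] Keep the balls of radius less than $2^{-j}$.
\item[(b)] Replace each $\eta$-thin ball of radius $2^{-j}$ by those balls from Lemma \ref{lemma-thin} which meet it.
\item[(c)] Among the $\eta$-thick balls of radius $2^{-j}$, choose a maximal disjoint subfamily $\mathcal T_j$. Remove all thick balls of this radius. For each $B'\in\mathcal T_j$, add at most $C(K,N)$ balls of radius $2^{-j-1}$ which meet and cover $3B'$.
\end{itemize}
Call the balls added in (c) \emph{roots of generation $j$}, and regard the members of $\mathcal F_0$ as roots of generation $-1$. Every member of $\mathcal F_l$ descends from a root through steps (a) and (b), and these steps do not increase the sum of the $D'$-th powers of the radii. Hence a root of generation $j$ has at most $C2^{(l-j)D'}$ descendants in $\mathcal F_l$. They all lie within distance $C2^{-j}$ of it.

By Proposition \ref{prop-thick}, $\#\mathcal T_j\le C\Psi(2^{-j})$. Since $D'<D(n,N)$,
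\begin{equation}\label{sum}
\#\mathcal F_l\le C2^{lD'}+C\sum_{j=0}^{l-1}2^{(l-j)D'}\Psi(2^{-j})\le C\Psi(2^{-l}).
\end{equation}
This proves \eqref{cover}, and so $\dim_\HH X\le D(n,N)$. The lower bound holds because $\HH^n(\mathcal R)>0$.

For the last assertion, note that bounded sets in all $\rcdkn$ spaces of essential dimension at most $n$ are now known to have upper box dimension less than $D''$. The first two paragraphs of the proof of Lemma \ref{lemma-thin} then give $i_1=i_1(K,N,D'')$ such that \emph{every} ball of radius $r\le1$ is covered by at most $2^{iD''}$ balls of radius $2^{-i}r$, for some $i\in\{1,\dots,i_1\}$. Starting from $B_R(x)$, apply this until all radii lie in $[2^{-i_1}r,r]$. The sum of the $D''$-th powers of the radii never exceeds $R^{D''}$, which gives the claim.
\end{proof}

Below the threshold $N_*(n)$, the same covers give more precise information.

\begin{theorem}\label{th-weyl}
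Let $(X,\d,\mm)$ be an $\rcdkn$ space of essential dimension $n\ge2$, with $N<n+4+\frac4{n-1}$. Then $\HH^n$ is finite on bounded sets and $\HH^n(X\setminus\mathcal R)=0$. If $X$ is compact, the number $\mathsf n(\Lambda)$ of eigenvalues of $-\Delta$ in $[0,\Lambda]$ satisfies
\[
\lim_{\Lambda\to\infty}\frac{\mathsf n(\Lambda)}{\Lambda^{n/2}}=\frac{\omega_n}{(2\pi)^n}\,\HH^n(X).
\]
\end{theorem}

\begin{proof}
We may again assume $n<N$. Here $\lambda<1$, so $\Psi(r)\le Cr^{-n}$, and $\HH^n$ is finite on bounded sets by \eqref{cover}. We claim that the functions
\[
f_r(x):=\frac{r^n}{\mm(B_r(x))},\qquad 0<r\le1,
\]
are uniformly $\mm$-integrable on every ball $B$. By doubling it suffices to consider $r=2^{-l}$.

We keep the notation of the previous proof; now $D'<n$. The integral of $f_r$ over a ball of radius at most $r$ is at most $Cr^n$. So, for $A>0$, the integral of $f_r$ over $B\cap\{f_r>A\}$ is at most $Cr^n$ times the number of members of $\mathcal F_l$ which meet $\{f_r>A\}$.

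Fix $i\in\N$ and let $l\ge i$. As in \eqref{sum}, the roots of generation less than $l-i$ have altogether at most $C2^{-i(n-D')}r^{-n}$ descendants in $\mathcal F_l$. Now let $l-i\le j<l$ and $B'\in\mathcal T_j$. The roots attached to $B'$ have at most $C_i$ descendants in $\mathcal F_l$, where $C_i$ denotes constants which may depend on $i$ but not on $l$ or $A$. If one of these descendants meets $\{f_r>A\}$, then $\mm(B')\le C_i2^{-jn}/A$ by doubling, and so $(B')^\eta\subset\{\theta\le C_i/A\}$. The sets $(B')^\eta$, $B'\in\mathcal T_j$, are disjoint, and each has $\vv$-measure at least $\eta^22^{-jn}$. Therefore
\[
\int_{B\cap\{f_r>A\}}f_r\,\d\mm\le C2^{-i(n-D')}+C_i\,\vv\big(B^+\cap\{\theta\le C_i/A\}\big).
\]
For $l<i$ the left-hand side vanishes when $A$ is large. Since $\vv(B^+)<\infty$, the claim follows by letting $A\to\infty$ and then $i\to\infty$.

Let $S$ be compact with $\mm(S)=0$, and let $S_r$ be its $r$-neighbourhood. The integral of $f_r$ over any ball of radius $r$ is at least $r^n/C$. Taking a maximal family of disjoint balls of radius $r$ centred in $S$, we find
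\[
r^n\Cov(S,2r)\le C\int_{S_r}f_r\,\d\mm\longrightarrow0 .
\]
So $\HH^n(S)=0$, and $\HH^n(X\setminus\mathcal R)=0$ by inner regularity.

The last assertion now follows as in \cite{AHT}. By Proposition \ref{heat}, the functions $(4\pi t)^{n/2}k_t$ are bounded by $Cf_{\sqrt t}$ and tend to $1/\theta$ a.e. By Vitali's theorem the heat trace satisfies $(4\pi t)^{n/2}\int k_t\,\d\mm\to\vv(X)=\HH^n(X)$, and Karamata's Tauberian theorem concludes the proof.
\end{proof}

For $n=1$, Weyl's law is known to hold for every $N$ \cite{IKY}. It therefore holds on all compact $\rcdkn$ spaces with $N<9$.

\section{Sharpness}

The examples below are those of Pan-Wei \cite{PW} and Dai-Honda-Pan-Wei \cite{DHPW}, built on the warping functions of Wei \cite{Wei}, with the one-dimensional fibre replaced by a torus. We include the computation because we need the exact value of $N$. When $D(n,N)=n$, equality in \eqref{main} is already attained by a flat torus.

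\begin{theorem}\label{th-ex}
Let $n\ge2$, $N\ge n+4+\frac4{n-1}$ and $K<0$. There is a compact $\rcdkn$ space $X$ of essential dimension $n$ with
\[
\dim_\HH X=D(n,N),\qquad\HH^n(X)=\infty,\qquad\lim_{\Lambda\to\infty}\mathsf n(\Lambda)/\Lambda^{n/2}=\infty .
\]
If $N$ is an integer, $X$ is a Gromov-Hausdorff limit of closed $N$-manifolds with $\Ric\ge K$.
\end{theorem}

\begin{proof}
By scaling, it suffices to find an example for some $K<0$. Put $q:=N-n$. We have $\lambda\ge1$, so \eqref{beta} gives $q=4\lambda(\beta+1)\ge2+2\lambda$. Let $\varrho$ be a smooth function on $[0,2]$ which is symmetric about $1$, positive on $(0,2)$, and equal to $r$ for $r\in[0,1/2]$. On $X:=[0,2]\times\mathbb T^{n-1}$, with coordinates $(r,v)$, consider
\[
g_\eps:=\d r^2+f^2|\d v|^2,\qquad f:=(\eps^2+\varrho^2)^{-\beta/2},\qquad\phi:=\sqrt\eps\,\varrho\,(\eps^2+\varrho^2)^{-1/4},
\]
and the probability measure $\mm_\eps$ proportional to $\phi^q\,{\rm vol}_{g_\eps}$. The tensor $\Ric_N$ is diagonal. For $0<r\le1/2$, its radial and tangential eigenvalues are
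\begin{align*}
-(n-1)\frac{f''}f-q\frac{\phi''}\phi&=\frac{(\lambda+3q/2)\,\eps^2}{(\eps^2+r^2)^2}\ge0,\\
-\frac{f''}f-(n-2)\frac{(f')^2}{f^2}-q\frac{f'\phi'}{f\phi}&=\beta\,\frac{(1+q)\eps^2+(q/2-1-\lambda)r^2}{(\eps^2+r^2)^2}\ge0 .
\end{align*}
On $[1/2,3/2]$, the functions $f$ and $\phi/\sqrt\eps$ converge smoothly to positive functions as $\eps\to0$. So $\Ric_N\ge K$ for some $K$ independent of $\eps\in(0,1)$. The double of $(X,g_\eps)$ is smooth and the boundary is totally geodesic, so the interior of $X$ is geodesically convex. The usual Jacobian computation (see \cite{St}) therefore shows that $(X,\d_{g_\eps},\mm_\eps)$ is an $\rcdkn$ space.

The distances $\d_{g_\eps}$ increase as $\eps\downarrow0$. Moving first away from the boundary and then along the torus, we see that
\[
\d_{g_\eps}\big((r,v),(r',v')\big)\le|r-r'|+C|v-v'|^{1/(1+\beta)} .
\]
Hence they converge uniformly to a distance $\d$. The measures $\mm_\eps$ converge to a multiple $\mm$ of $\varrho^{q/2-\lambda}\,\d r\,\d v$. By stability, $(X,\d,\mm)$ is a compact $\rcdkn$ space.

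On $\{0<r<2\}$ this space is the smooth weighted manifold with metric $\d r^2+\varrho^{-2\beta}|\d v|^2$. So its essential dimension is $n$. The Riemannian volume of this part is a multiple of $\int_0^2\varrho^{-\lambda}\,\d r=\infty$. Comparison with the Dirichlet eigenvalues of smooth subdomains then gives $\mathsf n(\Lambda)/\Lambda^{n/2}\to\infty$.

A curve of $g_\eps$-length $l\le1/2$ from $(0,v)$ to $(0,v')$ stays in $\{r\le l\}$, so $l\ge(\eps^2+l^2)^{-\beta/2}|v-v'|$. It follows that
\[
\d\big((0,v),(0,v')\big)\ge\min\big\{\tfrac12,\,|v-v'|^{1/(1+\beta)}\big\}.
\]
Thus $\{r=0\}$ has Hausdorff dimension $(n-1)(1+\beta)=n-1+\lambda=D(n,N)$, and so does $X$.

If $N$ is an integer, then $g_\eps+\phi^2g_{\mathbb S^q}$ is a smooth metric on the closed $N$-manifold $\mathbb S^{q+1}\times\mathbb T^{n-1}$. Its Ricci eigenvalues are the two above and
\[
-\frac{\phi''}\phi+(q-1)\frac{1-(\phi')^2}{\phi^2}-(n-1)\frac{f'\phi'}{f\phi}.
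\]
This is nonnegative for $r\le1/2$, where $\phi''\le0$, $0<\phi'\le1$ and $f'\le0$, and it is uniformly bounded below on $[1/2,3/2]$. Since $\phi\le C\sqrt\eps$, these manifolds converge to $(X,\d)$.
\end{proof}

\begin{corollary}\label{cor-nine}
If $N\le9$, the Hausdorff dimension of every $\rcdkn$ space equals its essential dimension, and in particular is an integer. For every integer $N\ge10$ there is a limit of closed $N$-manifolds with $\Ric\ge-1$ which has essential dimension $3$ and Hausdorff dimension $1+3/\sqrt2$.
\end{corollary}

\begin{proof}
For $n\ge2$ we have $N_*(n)=5+(n-1)+\frac4{n-1}\ge9$. So $D(n,N)=n$ whenever $N\le9$, and Theorem \ref{th-main} gives the first statement. For the second, apply Theorem \ref{th-ex} with $(n,N)=(3,10)$, and multiply the manifolds by shrinking flat tori of dimension $N-10$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Bakry-\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. 43 (2015).

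\bibitem{AHT} L. Ambrosio, S. Honda, D. Tewodrose, \emph{Short-time behavior of the heat kernel and Weyl's law on ${\rm RCD}^*(K,N)$ spaces}, Ann. Global Anal. Geom. 53 (2018).

\bibitem{AT} L. Ambrosio, D. Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014).

\bibitem{BG} C. Brena, L. Gennaioli, \emph{Improvement of the dimension bound for unweighted RCD spaces}, arXiv:2608.30684.

\bibitem{BGHZ} C. Brena, N. Gigli, S. Honda, X. Zhu, \emph{Weakly non-collapsed RCD spaces are strongly non-collapsed}, J. Reine Angew. Math. 794 (2023).

\bibitem{BPS} E. Bru\`e, E. Pasqualetto, D. Semola, \emph{Rectifiability of ${\rm RCD}(K,N)$ spaces via $\delta$-splitting maps}, Ann. Fenn. Math. 46 (2021).

\bibitem{BS} E. Bru\`e, D. Semola, \emph{Constancy of the dimension for ${\rm RCD}(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math. 73 (2020).

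\bibitem{CMi} F. Cavalletti, E. Milman, \emph{The globalization theorem for the curvature-dimension condition}, Invent. Math. 226 (2021).

\bibitem{CM1} F. Cavalletti, A. Mondino, \emph{Sharp and rigid isoperimetric inequalities in metric-measure spaces with lower Ricci curvature bounds}, Invent. Math. 208 (2017).

\bibitem{CM2} F. Cavalletti, A. Mondino, \emph{New formulas for the Laplacian of distance functions and applications}, Anal. PDE 13 (2020).

\bibitem{CC} J. Cheeger, T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I, II, III}, J. Differential Geom. 46 (1997) and 54 (2000).

\bibitem{CN} T. H. Colding, A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).

\bibitem{DHPW} X. Dai, S. Honda, J. Pan, G. Wei, \emph{Singular Weyl's law with Ricci curvature bounded below}, Trans. Amer. Math. Soc. Ser. B 10 (2023).

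\bibitem{DS} S. Daneri, G. Savar\'e, \emph{Eulerian calculus for the displacement convexity in the Wasserstein distance}, SIAM J. Math. Anal. 40 (2008).

\bibitem{Da} E. B. Davies, \emph{Non-Gaussian aspects of heat kernel behaviour}, J. London Math. Soc. 55 (1997).

\bibitem{DG} G. De Philippis, N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).

\bibitem{EKS} M. Erbar, K. Kuwada, K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015).

\bibitem{G} N. Gigli, \emph{Nonsmooth differential geometry: an approach tailored for spaces with Ricci curvature bounded from below}, Mem. Amer. Math. Soc. 251 (2018).

\bibitem{GH} N. Gigli, B.-X. Han, \emph{The continuity equation on metric measure spaces}, Calc. Var. Partial Differential Equations 53 (2015).

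\bibitem{GMS} N. Gigli, A. Mondino, G. Savar\'e, \emph{Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows}, Proc. London Math. Soc. 111 (2015).

\bibitem{GP} N. Gigli, E. Pasqualetto, \emph{Equivalence of two different notions of tangent bundle on rectifiable metric measure spaces}, Comm. Anal. Geom. 30 (2022).

\bibitem{GRS} N. Gigli, T. Rajala, K.-T. Sturm, \emph{Optimal maps and exponentiation on finite-dimensional spaces with Ricci curvature bounded from below}, J. Geom. Anal. 26 (2016).

\bibitem{Han} B.-X. Han, \emph{Ricci tensor on ${\rm RCD}^*(K,N)$ spaces}, J. Geom. Anal. 28 (2018).

\bibitem{Ho} S. Honda, \emph{New differential operator and noncollapsed RCD spaces}, Geom. Topol. 24 (2020).

\bibitem{IKY} A. Iwahashi, Y. Kitabeppu, A. Yonekura, \emph{One dimensional RCD spaces always satisfy the regular Weyl's law}, Proc. Amer. Math. Soc. 151 (2023).

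\bibitem{JLZ} R. Jiang, H. Li, H. Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. 44 (2016).

\bibitem{Ki} Y. Kitabeppu, \emph{A sufficient condition to a regular set being of positive measure on RCD spaces}, Potential Anal. 51 (2019).

\bibitem{KL} Y. Kitabeppu, S. Lakzian, \emph{Characterization of low dimensional ${\rm RCD}^*(K,N)$ spaces}, Anal. Geom. Metr. Spaces 4 (2016).

\bibitem{MN} A. Mondino, A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).

\bibitem{NPZ} D. Navarro, J. Pan, X. Zhu, \emph{Nonnegative Ricci curvature and virtual abelianness in dimensions less than 12}, arXiv:2606.27724.

\bibitem{OW} F. Otto, M. Westdickenberg, \emph{Eulerian calculus for the contraction in the Wasserstein distance}, SIAM J. Math. Anal. 37 (2005).

\bibitem{PW} J. Pan, G. Wei, \emph{Examples of Ricci limit spaces with non-integer Hausdorff dimension}, Geom. Funct. Anal. 32 (2022).

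\bibitem{St} K.-T. Sturm, \emph{On the geometry of metric measure spaces. II}, Acta Math. 196 (2006).

\bibitem{Wei} G. Wei, \emph{Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups}, Bull. Amer. Math. Soc. 19 (1988).

\end{thebibliography}

\end{document}
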